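# Global convergence towards terraces of pushed, pulled and nonlocally pulled fronts for parabolic gradient systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article describes the whole invasion process, wake included, for systems
$$u_t=-\nabla V(u)+u_{xx},$$
where $V$ is coercive and some components of $u$ are nonnegative "species" which cannot appear where they are absent. No sign, size or convexity condition is imposed on the interactions. In such systems a front may leave behind an unstable equilibrium, which is then invaded in its turn. It is proved that, for a generic $V$, every nonnegative solution starting from a localized disturbance converges, outside a central region of sublinear size, to a finite stack of travelling fronts. In the central region its time derivative goes to zero. Each front is pushed, or pulled with Bramson's logarithmic delay, or nonlocally pulled at a speed given by an explicit recursion over the preceding fronts. The system has no comparison principle. The proof combines exponential estimates on each species with a relative energy, defined on limit solutions only, which is finite for the three kinds of fronts.

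## 1 Introduction and statements of the main results

### 1.1 System, invariant orthant

The object of this paper is the system
$$u_t=-\nabla V(u)+u_{xx},\qquad x\in\mathbb R,\quad u(x,t)\in\mathbb R^d,\tag{1.1}$$
where $V$ is of class $C^\infty$ and satisfies
$$\liminf_{|u|\to\infty}\frac{u\cdot\nabla V(u)}{|u|^2}>0.\tag{H$_{\rm coerc}$}$$
An integer $N\le d$ is fixed, and the first $N$ components of $u$ are called *species*. Their equations have Kolmogorov's form: there are smooth functions $f_j$ such that
$$-\partial_jV(u)=u_jf_j(u),\qquad 1\le j\le N.\tag{H$_{\rm Kolm}$}$$
This holds for instance if $V$ is even in each species, as in coupled Ginzburg–Landau equations.

The set $Q=[0,+\infty)^N\times\mathbb R^{d-N}$ is invariant. A *solution* will always have a bounded, uniformly continuous initial condition with values in $Q$, in which no species vanishes identically. It is then global and bounded, and all species are positive for $t>0$.

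### 1.2 Invaded critical points

Let us assume that $V$ is *Morse*, meaning that its critical points in $Q$ are nondegenerate. They are then finite in number. Let $e$ be one of them and let $j\le N$. If $e_j>0$, then $f_j(e)=0$. If $e_j=0$, then the basis vector $\mathbf 1_j$ is an eigenvector of $D^2V(e)$, with eigenvalue $-f_j(e)\ne0$. The species able to invade $e$ form the set
$$J(e)=\{j\le N: f_j(e)>0\}.$$

**Definition 1.1 (internal stability).** The point $e$ is *internally stable* if $D^2V(e)$ is positive definite on $\{v: v_j=0\text{ for }j\in J(e)\}$.

Thus $e$ may be unstable, but only through absent species. If $N=d$, the origin is always internally stable.

### 1.3 Travelling fronts

A *front invading $e$* is a pair $(c,\phi)$, where $c>0$ and $\phi:\mathbb R\to Q$ is a bounded nonconstant solution of
$$\phi''+c\phi'=\nabla V(\phi),\qquad\phi(+\infty)=e.\tag{1.2}$$
Since $V$ is Morse, $\phi$ also converges at $-\infty$ to a critical point $e'$, its *wake*. Both limits are reached at exponential rates, and
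$$V(\phi(\xi))=V(e')+\tfrac12\phi'(\xi)^2+c\int_{-\infty}^\xi\phi'^2.\tag{1.3}$$
In particular $V(e')<V(e)$. Each species $\phi_j$ is either positive or identically zero, and
$$j\in J(e')\implies\phi_j\equiv0.\tag{1.4}$$
Indeed, near $-\infty$ one then has $(\phi_j'+c\phi_j)'\le0$, hence $(e^{c\xi}\phi_j)'\le0$, hence $\phi_j\le0$.

**Definition 1.2 (steep front, front led by a species).** The front is *steep* if $\phi-e=O(e^{-c\xi/2})$ at $+\infty$. It is *led by $j$* if $j$ is the only index of $J(e)$ for which the estimate $\phi_j=O(e^{-c\xi/2})$ fails.

### 1.4 Stacks of fronts and pulling speeds

A *stack* of length $n\ge0$ consists of critical points $e_0,\dots,e_n$ and fronts $(c_k,\phi_k)$, $1\le k\le n$. The front $\phi_k$ invades $e_{k-1}$ and has wake $e_k$, and $c_1>\dots>c_n$. By convention $c_0=+\infty$.

Fix a species $j$, which is omitted from the notation. For a bounded function $q$, let $\Lambda(q)$ be the top of the spectrum of $\partial_\xi^2+q$ in $L^2(\mathbb R)$. Set
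$$r_k=f_j(e_k),\qquad\Lambda_k=\Lambda\bigl(f_j(\phi_k)\bigr)\ge\max(r_{k-1},r_k).$$
Let $p_0=+\infty$ if the species is absent from $e_0$, and $p_0=0$ otherwise. Define recursively
$$G_k(s)=r_k+\Bigl(\frac s2-p_k\Bigr)_+^2,\qquad m_k=\max\bigl(\Lambda_k,G_{k-1}(c_k)\bigr),\qquad p_k=\frac{c_k}2-\sqrt{m_k-r_k}.\tag{1.5}$$
Then $G_k(c_k)=m_k$. Let $S_k(s)=s^2/4-G_k(s)$, that is,
$$S_k(s)=\frac{s^2}4-r_k\quad(s\le2p_k),\qquad S_k(s)=p_ks-p_k^2-r_k\quad(s\ge2p_k).\tag{1.6}$$
The quantity $e^{-tS_k(s)}$ measures how much of the species reaches the point $x=st$ from the first $k$ fronts and the regions they border.

**Definition 1.3 (pulling speeds).** For $j\in J(e_n)$, let
$$\nu_j=\min(p_n,\sqrt{r_n}),\qquad\sigma_j=\nu_j+\frac{r_n}{\nu_j}$$
if $p_n>0$, and let $\sigma_j=+\infty$ otherwise. The *pulling speed* of the stack is $\sigma=\max_{j\in J(e_n)}\sigma_j$, with $\sigma=0$ if $J(e_n)$ is empty.

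One has $\sigma_j\ge2\sqrt{r_n}$, and by (1.6),
$$\text{for }s>0,\quad S_n(s)\text{ has the sign of }s-\sigma_j.\tag{1.7}$$

**Definition 1.4 (admissible stack).** A stack is *admissible* if $e_0$ is internally stable and each front $(c_k,\phi_k)$ is of one of the two kinds below. Here $\sigma$ and $\sigma_j$ refer to the stack of the first $k-1$ fronts.

- *Pushed*: the front is steep and $c_k>\sigma$.
- *Pulled*: $c_k=\sigma=\sigma_j$ and the front is led by $j$. It is *locally* pulled if $c_k=2\sqrt{f_j(e_{k-1})}$, and *nonlocally* pulled if $c_k$ is larger.

### 1.5 Generic hypothesis

Hypothesis $(\mathrm H_{\rm gen})$ states that $V$ is Morse and that every admissible stack has the following three properties.

- **(G1)** The point $e_n$ is internally stable.
- **(G2)** If $n\ge1$, then $\Lambda_n\ne c_n^2/4$ for every $j\in J(e_n)$. The speeds $\sigma_j$ that are less than $c_n$ are pairwise distinct, and for each of them $p_n\ne\sqrt{r_n}$.
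- **(G3)** If $\sigma<c_n$, then no steep front invades $e_n$ at the speed $\sigma$ or $c_n$. Moreover, up to translation, only countably many fronts invading $e_n$ are either steep and faster than $\sigma$, or led by $j$ with speed $\sigma=\sigma_j$.

### 1.6 Main results

**Theorem 1 (global convergence towards a terrace).** *Assume $(\mathrm H_{\rm coerc})$, $(\mathrm H_{\rm Kolm})$ and $(\mathrm H_{\rm gen})$. Let $u$ be a solution whose initial condition equals an internally stable critical point $e_0$ for large positive $x$.*

1. *There exist an admissible stack issued from $e_0$, whose last point $e_n$ is a local minimum of $V$, and $C^1$ functions $x_k(t)$ with $x_k'(t)\to c_k$, such that the terrace*
$$\mathcal T(x,t)=e_0+\sum_{k=1}^n\bigl[\phi_k(x-x_k(t))-e_{k-1}\bigr]$$
*satisfies, for every $\varepsilon>0$,*
$$\sup_{x\ge\varepsilon t}|u(x,t)-\mathcal T(x,t)|\to0\quad\text{as }t\to+\infty.$$
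2. *If the $k$-th front is locally pulled, then $x_k(t)=c_kt-\dfrac3{c_k}\ln t+O(1)$.*
3. *Suppose that the initial condition also equals an internally stable critical point for large negative $x$, so that a second terrace travels to the left. Then the last points of the two terraces lie on the same level of $V$. For small $\varepsilon>0$,*
$$\int_1^{+\infty}\!\!\int_{|x|\le\varepsilon t}u_t^2\,dx\,dt<+\infty\qquad\text{and}\qquad\sup_{|x|\le\varepsilon t}|u_t(x,t)|\to0.$$

Let $V_0$ satisfy $(\mathrm H_{\rm coerc})$ and $(\mathrm H_{\rm Kolm})$. Let $\mathcal V$ be the set of potentials $V_0+W$, where $W$ satisfies $(\mathrm H_{\rm Kolm})$ and tends to zero at infinity with all its derivatives. With uniform convergence of each derivative of $W$, this is a separable complete metrizable space.

**Theorem 2 (genericity).** *Hypothesis $(\mathrm H_{\rm gen})$ holds on a residual subset of $\mathcal V$.*

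*Remarks.*

1. For $N=d$ and a generic potential, Theorem 1 applies to all nonnegative compactly supported data in which each species is present. No front is assumed to exist or to be stable. The stack may depend on the initial condition.
2. A nonlocally pulled front is neither steep nor at the linear spreading speed. It is selected although the initial disturbance has compact support.
3. Theorem 1 uses $(\mathrm H_{\rm gen})$ only for the stacks issued from $e_0$. For Ginzburg–Landau systems with positive definite coupling, the hypothesis reduces to finitely many inequalities (Appendix B).
4. The perturbations used for Theorem 2 can be symmetrized, so it also holds among potentials that are even in the species.
5. Sign-changing species are not covered, and conclusion 3 does not identify the stationary profiles in the central region.

### 1.7 Short historical review

For scalar equations, convergence to stacked fronts goes back to Fife and McLeod [FM]. The general theory of terraces rests on comparison and zero-number arguments [DGM, Po].

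For gradient systems, the energy in travelling frames replaces comparison [Mu, GR, GJ, R1]. Risler [R2] obtained the global description for generic potentials when all equilibria involved are stable. Oliver-Bonafoux and Risler [OR1], the starting point of this paper, allowed the invaded point to be unstable. They proved convergence at the leading edge when the invasion is pushed, and left the wake undescribed. In [OR2] they conjecture that steep solutions always invade through pushed or pulled fronts, and point to the infinite energy of pulled fronts as an obstacle. The statement of Theorem 1 about the first front confirms this in the present class. Selection results for pulled fronts in general systems are local, and rest on spectral assumptions [AS, AHS].

When intermediate states are unstable, a front can be accelerated by those ahead of it. This was found by Holzer and Scheel [HS] and by Girardin and Lam [GL]. Hamilton–Jacobi methods give the speeds of three Lotka–Volterra competitors in certain regimes [LLL]. The 2026 survey [LWY] describes that work as the only one treating three fronts of distinct speeds without a comparison principle. The role of the eigenvalue $\Lambda$ was identified for scalar equations in a prescribed moving medium [GGM, LNY], and (1.5) iterates the mechanism of those papers. The stability of a superposition of two fronts around an unstable state is studied at the linear level in [GH].

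Within the gradient class, Theorem 1 gives speeds and profiles, globally, for any number of species and fronts, and for interactions of any sign and strength.

Several tools are borrowed:

- comparing energies at neighbouring speeds (Section 3.4) comes from [GR];
- the Gaussian barriers of Section 3.5 are modelled on [HNRR], and the delay itself is Bramson's [Br];
- Section 3.6 follows the relaxation argument used in [R2];
- the transversality method is that of [JR] and of the work of Joly, Oliver-Bonafoux and Risler reported in [OR1].

## 2 Preliminaries

### 2.1 Compactness and conventions

All derivatives of a solution are bounded for $t\ge1$. If $t_l\to+\infty$, the functions $u(y_l+\cdot,t_l+\cdot)$ therefore converge along a subsequence, locally with all derivatives, to a bounded entire solution with values in $Q$. This is called a *limit solution around $(y_l,t_l)$*.

The maximum principle will be applied only to scalar quantities built from single species and from norms of groups of components. Differential inequalities for norms hold in the sense of distributions, by Kato's inequality. The letter $C$ denotes constants that may change from line to line.

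### 2.2 Scalar linear equations

Let $w>0$ solve $w_t=w_{xx}+gw$ on $\mathbb R\times(0,+\infty)$, with $g$ bounded. The parabolic Harnack inequality gives, for $1\le t<t'$,
$$\ln w(x',t')\ge\ln w(x,t)-C\Bigl(1+t'-t+\frac{(x'-x)^2}{t'-t}\Bigr).\tag{2.1}$$

**Lemma 2.1 (growth along a path).** *Let $q$ be bounded and continuous, $s\in\mathbb R$ and $\varepsilon>0$. There exist $R,\eta,C>0$ with the following property. Let $\gamma$ be a $C^1$ path on $[t_1,t_2]$, with $t_1\ge1$ and $t_2\ge t_1+1$. Suppose that $|\gamma'-s|\le\eta$ and that $g(\gamma(t)+\xi,t)\ge q(\xi)-\eta$ for $|\xi|\le R$. Then*
$$\ln w(\gamma(t_2),t_2)\ge\ln w(\gamma(t_1),t_1)+\bigl(\Lambda(q)-s^2/4-\varepsilon\bigr)(t_2-t_1)-C.$$

*Proof.* For large $R$, the principal Dirichlet eigenvalue $\lambda$ of $\partial^2+q$ on $(-R,R)$ exceeds $\Lambda(q)-\varepsilon/2$. Let $\psi>0$ be its eigenfunction and $\rho=\psi'/\psi$. For $a>1$ and $\xi=x-\gamma(t)$, set
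$$B=e^{(\Lambda(q)-s^2/4-\varepsilon)t-s\xi/2}\,\psi(\xi)^a.$$
Then
$$\frac{B_t-B_{xx}-gB}B\le-\frac\varepsilon2+(a-1)|\lambda-q|+\eta\Bigl(1+\frac{|s|}2\Bigr)+a\eta|\rho|-a(a-1)\rho^2.$$
The right-hand side is negative if $a$ is close to $1$ and $\eta$ is then chosen small. By (2.1), $w\ge C^{-1}w(\gamma(t_1),t_1)$ on $|\xi|\le R$ at time $t_1+1$. Comparison with a multiple of $B$ concludes. ∎

**Lemma 2.2 (corrector).** *Let $q$ be continuous and converge exponentially to $q_\pm$ at $\pm\infty$, and let $\lambda>\Lambda(q)$. There is a positive function $\psi$ with $\psi''+q\psi\le\lambda\psi$, such that $\psi$ has positive limits at $\pm\infty$ and $\psi',\psi''$ tend to zero there.*

*Proof.* Solve $-\psi''+(\lambda-q)\psi=1$ by adding an element of $H^2$ to a smooth function equal to $1/(\lambda-q_\pm)$ near $\pm\infty$. The negative part of $\psi$ has compact support. Testing the equation against it and using $\lambda>\Lambda(q)$ shows that it vanishes. At a zero of $\psi\ge0$ one would have $\psi''=-1$, which is impossible. ∎

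**Lemma 2.3 (entire solutions on a half-line).** *Let $k\ge0$ and $\alpha>0$. Suppose that, for $\xi\ge0$ and all $t\in\mathbb R$,*
$$|w|\le M(1+\xi),\qquad|w_t-w_{\xi\xi}+kw|\le Me^{-\alpha\xi}.$$
*Then the following hold for $\xi\ge1$, with positive constants depending only on $k,\alpha,M$.*

1. *If $k>0$, then $|w|+|w_\xi|\le Ce^{-\alpha'\xi}$.*
2. *If $k=0$, there is a number $A$, independent of time, such that $|w-A\xi|\le C$ and $|w_\xi-A|\le C/\xi$.*

*Proof.* If $k>0$, compare $\pm w$ with $Ce^{-\alpha'\xi}+M(1+\xi)e^{-k(t-t_0)}$ and let $t_0\to-\infty$.

If $k=0$, solve the equation with the same right-hand side and boundary values, starting from zero at time $t_0$. These solutions are bounded by $C(2-e^{-\alpha\xi})$. As $t_0\to-\infty$ they yield a bounded entire solution $w_0$. The odd extension of $w-w_0$ is an entire caloric function bounded by $C(1+|\xi|)$, hence equals $A\xi$.

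The gradient bounds are interior estimates, on cylinders of radius $1/2$ and $\xi/2$ respectively. ∎

### 2.3 Relative energy in a travelling frame

In the frame $\xi=x-ct$, system (1.1) reads
$$U_t=U_{\xi\xi}+cU_\xi-\nabla V(U).\tag{2.2}$$
Let $e$ be a critical point such that $c^2/4+D^2V(e)\ge0$. Let $\Phi$ be a smooth function which is constant near $-\infty$, solves (1.2) near $+\infty$, and tends exponentially to $e$. With $w=e^{c\xi/2}(U-\Phi)$, set
$$\mathcal E[U]=\int_{\mathbb R}\Bigl\{\tfrac12w_\xi^2+\tfrac{c^2}8w^2+e^{c\xi}\bigl[V(U)-V(\Phi)-(\Phi''+c\Phi')\cdot(U-\Phi)\bigr]\Bigr\}d\xi.$$

**Proposition 2.4 (relative energy).** *Consider the entire solutions of (2.2) such that $|U|\le M$ and $|U-\Phi|\le Me^{-c\xi/2}$. On the set of their profiles, $\mathcal E$ is bounded and continuous for the $C^1_{\rm loc}$ topology. Along each of them,*
$$\frac d{dt}\mathcal E[U(\cdot,t)]=-\int_{\mathbb R}e^{c\xi}U_t^2\,d\xi$$
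*holds in integrated form.*

*Proof.* The function $w$ is bounded and solves
$$w_t=w_{\xi\xi}-\tfrac{c^2}4w-e^{c\xi/2}\bigl[\nabla V(U)-\Phi''-c\Phi'\bigr].$$
For $\xi\ge0$, the right-hand side equals $w_{\xi\xi}-(c^2/4+D^2V(e))w+O(e^{-\alpha\xi})$, and the integrand of $\mathcal E$ equals
$$\tfrac12w_\xi^2+\tfrac12\bigl(c^2/4+D^2V(e)\bigr)w\cdot w+O(e^{-\alpha\xi}).$$
Apply Lemma 2.3 in an eigenbasis of $D^2V(e)$. Boundedness of $w$ forces $A=0$. The integrand is therefore uniformly $O(\xi^{-2})$ at $+\infty$, and it is $O(e^{c\xi})$ at $-\infty$. This proves boundedness and continuity.

By Schauder estimates $w_t$ is bounded, so the flux $w_\xi\cdot w_t$ vanishes at both ends. The identity follows by integration by parts. ∎

**Corollary 2.5 (Liouville property).** *Suppose that no steep front invades $e$ at the speed $c$. Then every bounded entire solution with values in $Q$ such that $|u-e|\le Me^{-c(x-ct)/2}$ is identically equal to $e$.*

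*Proof.* Take $\Phi\equiv e$. The energy is monotone and bounded, so the limits of time translates of $U$ as $t\to\pm\infty$ are stationary. By assumption they equal $e$. The energy thus tends to $0$ at both ends of time, and is constant. So $U$ is stationary, hence equal to $e$. ∎

### 2.4 Limit sets along a curve

Let $Y(t)$ be Lipschitz. Let $\Omega$ be the set of limit points of $u(Y(t)+\cdot,t)$ in $C^1_{\rm loc}$ as $t\to+\infty$. It is compact and connected. Limit solutions around points $(Y(t_l),t_l)$ are said to be *along $Y$*. The first part of the next lemma is Conley's classical argument; see [Be].

**Lemma 2.6 (limit sets).**

1. *Assume $Y'\to c$. Let $\mathcal F:\Omega\to\mathbb R$ be continuous and nonincreasing along limit solutions, viewed in the frame of speed $c$. Suppose that $\mathcal F$ is constant on a time interval only if the solution is stationary there. Suppose also that $\mathcal F$ takes countably many values at stationary points. Then all limit solutions along $Y$ are stationary in this frame.*
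2. *Assume that every limit solution along $Y$ is a front of speed $c$, taken from a family which is countable up to translation. Then there are a front $\phi$ and a $C^1$ function $x(t)$ such that $x-Y$ is bounded, $x'\to c$, and $u(x(t)+\cdot,t)\to\phi$ locally uniformly.*

*Proof.* 1. Extend $\mathcal F$ continuously to $C^1_{\rm loc}$ by Tietze's theorem, and let $F(t)=\mathcal F[u(Y(t)+\cdot,t)]$. Suppose that $\liminf F<a<a'<\limsup F$, where $a$ is not a stationary value. There are intervals $[t_l,t_l']$, with $t_l\to+\infty$, on which $F\ge a$, with $F(t_l)=a$ and $F(t_l')=a'$. Consider a limit solution around $(Y(t_l),t_l)$.

If $t_l'-t_l$ stays bounded, $\mathcal F$ increases along this solution. If $t_l'-t_l\to+\infty$, then $\mathcal F=a$ for all $t\ge0$, so $a$ is a stationary value. Both are impossible. Hence $F$ converges, $\mathcal F$ is constant on $\Omega$, and the claim follows.

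2. The set $\Omega$ contains no constant, so the translates of a given front form a closed subset of $\Omega$. By Sierpiński's theorem, a compact connected metric space admits no nontrivial countable partition into closed sets. Thus $\Omega$ consists of bounded translates of a single $\phi$.

Choose $x(l)=Y(l)+O(1)$ at integer times so that $u(x(l)+\cdot,l)\to\phi$. Then $u(x(l)+\xi,l+t)\to\phi(\xi-ct)$, whence $x(l+1)-x(l)\to c$. Interpolation gives $x(t)$. ∎

## 3 Proof of the main results

### 3.1 Set-up and scheme of the proof

Let $u$ be as in Theorem 1. After a translation, $u(x,0)=e_0$ for $x\ge0$, so that
$$|u(x,t)-e_0|\le Ce^{Ct-x^2/4t}\qquad(x\ge0).\tag{3.1}$$

Say that $u$ *follows* a stack of length $n\ge1$ if there are positions with $x_k'\to c_k$ such that $u-\mathcal T\to0$ uniformly on $x\ge x_n(t)-L$, for every $L$. By convention $u$ follows the stack of length zero.

Assume that $u$ follows an admissible stack of length $n$, and write
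$$e=e_n,\qquad J=J(e),\qquad v=u-e.$$
If $n=0$, let $\ell\equiv+\infty$. If $n\ge1$, choose a $C^1$ function $\ell$ with $\ell'\to c_n$ and $x_n-\ell\to+\infty$. Take this divergence so slow that $u-\mathcal T\to0$ uniformly on $x\ge\ell(t)-L$, for every $L$. The *invasion speed* of $e$ is
$$\bar c=\inf\Bigl\{c>0:\sup_{ct\le x\le\ell(t)}|v(x,t)|\to0\Bigr\},$$
where the supremum over an empty set is zero. It is finite by (3.1), and $\bar c\le c_n$.

**Proposition 3.1 (one more front).** *One has $\sigma\le\bar c$. If $\bar c>0$, there is a front of speed $\bar c$ which extends the stack to an admissible stack followed by $u$. If this front is locally pulled, conclusion 2 of Theorem 1 holds for it.*

Section 3.2 estimates the species ahead of the next front, up to factors $e^{o(t)}$. Sections 3.3 to 3.5 turn these estimates into tail bounds that are uniform in time. Those bounds make an energy finite on limit solutions, from which the faster fronts have disappeared. The cases $\bar c>\sigma$ and $\bar c=\sigma$ produce pushed and pulled fronts respectively.

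### 3.2 Exponential size of the species

Each species solves the linear equation $\partial_tu_j=\partial_x^2u_j+gu_j$, with the bounded coefficient $g=f_j(u)$. In this subsection, $c_{n+1}$ stands for $\bar c$.

**Lemma 3.2 (lower bound).** *For every species $j$, every $k\le n$ and every $s\in(c_{k+1},c_k)$,*
$$\liminf t^{-1}\ln u_j(st,t)\ge-S_k(s).$$
*For $k\ge1$, one also has $\liminf t^{-1}\ln u_j(x_k(t),t)\ge-S_k(c_k)$.*

*Proof.* Along rays with slope in $(c_{k+1},c_k)$, the coefficient $g$ tends to $r_k$, locally uniformly in the slope. Lemma 2.1, applied along the ray, gives the bound $r_k-s^2/4$. This is the claim when $s\le2p_k$. It settles the case $k=0$, unless the species is present in $e_0$, in which case $S_0=0$ and the claim is obvious.

Let $k\ge1$ and argue by induction. Lemma 2.1 along $x_k$, with $q=f_j(\phi_k)$, gives the bound $\Lambda_k-c_k^2/4$ at $x_k(t)$. By (2.1), one can pass from a ray of slope $c_k\pm\varepsilon$ at time $(1-\varepsilon)t$ to $x_k(t)$, or conversely, at a cost $O(\varepsilon t)$. The induction hypothesis therefore gives the bound $G_{k-1}(c_k)-c_k^2/4$ at $x_k(t)$. The larger of these two bounds is $-S_k(c_k)$.

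Finally let $s>2p_k$. On the ray of slope $c_k-\varepsilon$, the bound $-S_k(c_k)-O(\varepsilon)$ holds. Join this ray to $(st,t)$ by a segment of velocity $2p_k$. By Lemma 2.1, $\ln u_j$ grows along the segment at a rate at least $r_k-p_k^2-\varepsilon$. The function $-tS_k(x/t)=-p_kx+(p_k^2+r_k)t$ grows along it at the rate $r_k-p_k^2$. Letting $\varepsilon\to0$ concludes. ∎

**Corollary 3.3 (position of the pulling speed).** *One has $\sigma<c_n$ and $\sigma\le\bar c$.*

*Proof.* Since $u$ is bounded, Lemma 3.2 gives $S_k(c_k)\ge0$ for all species and all $k\ge1$.

Let $n\ge1$ and $j\in J$. By (1.4), $\phi_{n,j}\equiv0$, so the species is absent from $e_{n-1}$ and $r_{n-1}\ne0$. Let us check that $S_{n-1}(c_n)>0$.

- If $r_{n-1}>0$, admissibility and (1.7) give $S_{n-1}(c_n)\ge0$. In case of equality, (G2) shows that $\phi_n$ is led by $j$, which contradicts $\phi_{n,j}\equiv0$.
- If $r_{n-1}<0$ and $p_{n-1}\ge0$, then $S_{n-1}(c_n)\ge-r_{n-1}>0$ by (1.6).
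- If $r_{n-1}<0$ and $p_{n-1}<0$, then $S_{n-1}$ is strictly decreasing on $(0,+\infty)$, and $S_{n-1}(c_{n-1})\ge0$.

Thus $G_{n-1}(c_n)<c_n^2/4$. Also $\Lambda_n\le m_n\le c_n^2/4$, and $\Lambda_n\ne c_n^2/4$ by (G2). Hence $S_n(c_n)>0$, that is, $\sigma_j<c_n$. For $n=0$ this inequality is trivial.

If $\bar c<s<\sigma_j$, then $S_n(s)<0$, and Lemma 3.2 contradicts the boundedness of $u$. ∎

From now until the end of Section 3.5, it is assumed that $\bar c>0$.

**Lemma 3.4 (upper bound).** *There is $b_0>\bar c$ such that, for $j\in J$ and uniformly for $s\in[\bar c,b_0]$,*
$$t^{-1}\ln u_j(st,t)\le o(1)-\begin{cases}\nu_j(s-\bar c)&\text{if }\sigma_j=\bar c\text{ and }\nu_j<\sqrt{r_n},\\[2pt](s^2-\bar c^2)/4&\text{otherwise.}\end{cases}$$

*Proof.* Define $G^*=G_n$ for $s\le c_n$. For $k=n-1,\dots,0$, extend it to $[c_{k+1},c_k]$ by
$$\sqrt{G^*(s)-r_k}=\sqrt{G^*(c_{k+1})-r_k}+(s-c_{k+1})/2.$$
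By (1.5) and downward induction, $G^*\ge G_k$ on this interval, and $G^*(c_k)\ge m_k\ge\Lambda_k$ for $k\ge1$.

The function $H=\max(G^*,\bar c^2/4)$ is nondecreasing on $[\bar c,+\infty)$ and satisfies $H-H'^2\ge r_k$ on $(c_{k+1},c_k)$. Given $\varepsilon>0$, multiply $H'$ by a cutoff vanishing near $\bar c$, near each $c_k$, and near the finitely many points where $H$ is not smooth. Integrating gives a smooth function $G$, constant to the left of $\bar c$, with
$$H+2\varepsilon\le G\le H+3\varepsilon,\qquad0\le G'\le H',\qquad G'(c_k)=0.$$

Let $S=s^2/4-G$. Let $\psi_k$ be the corrector of Lemma 2.2 for $q=f_j(\phi_k)$ and $\lambda=\Lambda_k+\varepsilon$. Set
$$\Psi=\prod_{k=1}^n\psi_k(x-x_k(t)),\qquad B=e^{-tS(x/t)}\Psi.$$
Then
$$\frac{B_t-B_{xx}-gB}B=G-G'^2-g+\frac{S''}t+\frac{\Psi_t+2S'\Psi_x-\Psi_{xx}}\Psi.\tag{3.2}$$
Consider the region $x\ge\min(\ell(t),(\bar c+\varepsilon')t)$, where $u-\mathcal T\to0$ uniformly. Take a sequence of points in it with $t\to+\infty$, and extract a subsequence.

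- If $x-x_k(t)\to\xi$ for some $k$, then $2S'-x_k'\to0$. The expression (3.2) tends to $G(c_k)-f_j(\phi_k(\xi))-\psi_k''(\xi)/\psi_k(\xi)\ge\varepsilon$.
- If the points move away from all fronts, the last term of (3.2) tends to zero, and the lower limit of (3.2) is at least $2\varepsilon$.

So $B$ is a supersolution in this region after some time $t_0$.

For small $\varepsilon'$ one has $S\le0$ on the left boundary at large times. At time $t_0$, the bound (3.1) and the inequality $G\ge G_0$ near $+\infty$ give $u_j\le CB$. Hence $u_j\le CB$ throughout the region. Between $\bar ct$ and the left boundary the same bound holds because $u$ is bounded. Therefore
$$t^{-1}\ln u_j(st,t)\le H(s)-s^2/4+o(1)$$
uniformly for $s\ge\bar c$.

It remains to evaluate $H$ near $\bar c$. If $\sigma_j<\bar c$, then $G_n(\bar c)<\bar c^2/4$, so $H=\bar c^2/4$ there. If $\sigma_j=\bar c$ and $p_n>\sqrt{r_n}$, then $G_n=r_n=\bar c^2/4$ there. By (G2), the only other case is $\sigma_j=\bar c$ with $p_n<\sqrt{r_n}$. Then $H=G_n$ and $S_n(s)=\nu_j(s-\bar c)$. ∎

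### 3.3 Invasion point

For small $\delta>0$, the *invasion point* is
$$X(t)=\sup\bigl(\{0\}\cup\{x\le\ell(t):|v(x,t)|\ge\delta\}\bigr).$$
It is upper semicontinuous, $\limsup X(t)/t\le\bar c$, and $\ell-X\to+\infty$.

Split $v$ into $u_J=(u_j)_{j\in J}$ and the vector $z$ of its other components. By (G1) there is $\mu>0$ such that, for $X(t)\le x\le\ell(t)$,
$$|z|_t-|z|_{xx}+\mu|z|\le C|u_J|^2.\tag{3.3}$$

**Lemma 3.5 (slower species are steep).** *For every $b>\bar c$ close enough to $\bar c$, there are $C$ and $\bar c/2<\beta<c_*<\bar c$ with the following property, for all small $\delta$ and then all large $t_1$. Let $P$ be a $C^1$ function on $[t_1,T]$ with*
$$P(t_1)\ge bt_1,\qquad P'\ge c_*,\qquad P\ge X.$$
*Then, for every $i\in J$ with $\sigma_i<\bar c$,*
$$u_i(x,t)\le C\delta e^{-\beta(x-P(t))}\qquad\text{for }P(t)\le x\le bt.$$

*Proof.* Let us first choose $q$, $\psi$ and $\lambda<\bar c^2/4$ with $\psi''+q\psi\le\lambda\psi$.

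If $\bar c<c_n$, take $b<c_n$, $q=\lambda=f_i(e)$ and $\psi=1$.

If $\bar c=c_n$, take $b<c_{n-1}$, $q=f_i(\phi_n)$, $\lambda\in(\Lambda_n,c_n^2/4)$, and the corrector $\psi$ of Lemma 2.2. Evaluate $q$ and $\psi$ at $x-x_n(t)$. In this case $u_i\to0$ on $[\ell(t),bt]$, by (1.4).

In both cases, on the region considered, $u_i\le\delta$ and $|f_i(u)-q|\le C\delta$. The function $B=e^{-\beta(x-P)}\psi$ satisfies
$$\frac{B_t-B_{xx}-f_i(u)B}B\ge\beta c_*-\beta^2-\lambda-C|2\beta-\bar c|-C\delta-o(1).$$
This is positive when $(\beta,c_*)$ is close to $(\bar c/2,\bar c)$ and $\delta$ is small.

Such a choice also ensures $\beta(b-c_*)<(b^2-\bar c^2)/4$. Since $P\ge c_*t$, Lemma 3.4 then gives $u_i\le\delta B$ on $x=bt$. The region has no initial boundary, and the maximum principle concludes. ∎

### 3.4 Pushed invasion: the case $\bar c>\sigma$

By (G3), the speeds greater than $\sigma$ of steep fronts invading $e$ form a countable set $\mathcal P$. Increasing $c_*$, we may assume that $c_*>\sigma$ and $c_*\notin\mathcal P$. For $c\in[c_*,\bar c)\setminus\mathcal P$, let
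$$Z_c(t)=ct+\max\Bigl(bt_1,\ \max_{t_1\le\tau\le t}\bigl(X(\tau)-c\tau\bigr)\Bigr),\qquad Z=Z_{c_*}.$$
Then $\limsup Z_c/t\le\bar c$, and $\ell-Z_c\to+\infty$ because $c<c_n$.

**Step 1: tail bound.** Apply Lemma 3.5 with $P(\tau)=Z_c(t)+c(\tau-t)$ on $[t_1,t]$. It covers every index of $J$.

Next apply (3.3) between $P$ and $\ell_b(\tau)=\min(\ell(\tau),b\tau)$, with the supersolution
$$Ce^{-\beta(x-P(\tau))}+\sup_{t_1\le\tau'\le\tau}e^{-\mu(\tau-\tau')}|v(\ell_b(\tau'),\tau')|.$$
Since $v\to0$ on $[\ell_b,\ell]$, this gives
$$|v(x,t)|\le Ce^{-\beta(x-Z_c(t))}+o(1)\quad\text{uniformly for }x\le\ell(t).\tag{3.4}$$

Two consequences will be used. First, $X(\tau)-c\tau$ is unbounded above, since otherwise (3.4) would give $\bar c\le c$.

Second, take $L$ large. At a large time $t$, the function $v$ is as small as desired on $[Z(t)+L,\ell(t)+2L]$. By the heat kernel bound, it stays below $\delta$ on $[Z(t)+2L,\ell(t)+L]$ during one unit of time. Hence
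$$Z(t+1)\le Z(t)+C.\tag{3.5}$$

**Step 2: the invasion point does not lag.** Let $\tau_c(t)$ be the last time at which the inner maximum in $Z_c(t)$ is attained. It tends to $+\infty$. We claim that $t-\tau_c(t)$ is bounded.

Otherwise, take $t_l$ with $t_l-\tau_c(t_l)\to+\infty$, and a limit solution around $(X(\tau_c(t_l)),\tau_c(t_l))$. It satisfies $|v(0,0)|\ge\delta$. By (3.4) it also satisfies $|v|\le Ce^{-\beta(x-ct)}$ for all $t\in\mathbb R$. Since $c\notin\mathcal P$, this contradicts Corollary 2.5.

The claim implies that $Z_c-Z$ is bounded. Therefore, for every $c<\bar c$,
$$Z(t)-Z(\tau)\ge c(t-\tau)-C_c\qquad(t\ge\tau).\tag{3.6}$$
Together with (3.5), the claim also shows that no limit solution along $Z$ is identically equal to $e$.

**Step 3: limit solutions are fronts.** Consider a limit solution $u_\infty$ around $(Z(t_l),t_l)$. By Helly's theorem, we may assume that $Z(t_l+\cdot)-Z(t_l)$ converges pointwise to a nondecreasing function $Z_\infty$. Then $u_\infty-e$ and its derivatives are $O(e^{-\beta(x-Z_\infty(t))})$. For $0<c<2\beta$, the energy
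$$E_c(t)=\int_{\mathbb R}e^{c(x-ct)}\Bigl(\tfrac12(\partial_xu_\infty)^2+V(u_\infty)-V(e)\Bigr)dx$$
is finite and continuous in $c$. It satisfies
$$|E_c(t)|\le C_ce^{c(Z_\infty(t)-ct)},\qquad E_c'(t)=-\int_{\mathbb R}e^{c(x-ct)}|\partial_tu_\infty+c\,\partial_xu_\infty|^2dx.\tag{3.7}$$
For $c<\bar c$, the bound (3.6) shows that $E_c(t)\to0$ as $t\to-\infty$. So $E_c\le0$, and by continuity $E_{\bar c}\le0$.

Suppose that $E_{\bar c}(t_0)<0$ for some $t_0$. Then $E_{c'}(t_0)<0$ for some $c'\in(\bar c,2\beta)$. By (3.7), $Z_\infty(t)\ge c't-C$ for $t\ge t_0$.

Choose $c\in(\bar c,c')\setminus\mathcal P$. The function $Z(\tau)-c\tau$ tends to $-\infty$. Let $\tau_l$ realize its supremum over $[t_l,+\infty)$ up to an error of $1$. Its increase between $t_l$ and $\tau_l$ tends to $+\infty$, so $\tau_l-t_l\to+\infty$ by (3.5). A limit solution around $(Z(\tau_l),\tau_l)$ therefore satisfies $|v|\le Ce^{-\beta(x-ct)}$ for all times. It differs from $e$ by Step 2, and this contradicts Corollary 2.5.

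Hence $E_{\bar c}\equiv0$, and $u_\infty$ is a steep front of speed $\bar c$.

By (G3), it follows that $\bar c\ne c_n$. Apply Lemma 2.6(2), with $Y$ the piecewise linear interpolation of $Z$ at integer times. It gives local convergence to a single front. By (3.4) the convergence is uniform up to $\ell(t)$. Proposition 3.1 is proved in this case.

### 3.5 Pulled invasion: the case $\bar c=\sigma$

Let $j$ be the unique index with $\sigma_j=\sigma$. Write $r=f_j(e)$, $\nu=\nu_j$ and $J'=J\setminus\{j\}$. Then $\nu\sigma=\nu^2+r$ and $2\nu\le\sigma<c_n$. We may take $b_0<c_n$.

By Lemma 3.4, $|u_J|\le e^{-\nu(x-\sigma t)+o(t)}$ on $[\sigma t,b_0t]$. On $[(\sigma+\varepsilon)t,b_0t]$, inequality (3.3) thus has the supersolution
$$Ce^{-2\nu(x-(\sigma+\varepsilon)t)}+Ce^{\alpha(x-b_0t)},\qquad\text{where }\alpha>0,\quad\alpha^2+\alpha b_0\le\mu.$$
Fix $b>\sigma$ so close to $\sigma$ that Lemma 3.5 applies and $\alpha(b_0-b)\ge2\nu(b-\sigma)$. Then
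$$|z(bt,t)|\le e^{-2\nu(b-\sigma)t+o(t)}.\tag{3.8}$$

Let $R=u_j+|z|$, and let $P$ be as in Lemma 3.5. Then $R\le2\delta$ at $x=P(t)$, and on $P(t)\le x\le bt$,
$$R_t-R_{xx}-rR\le CR^2+C\delta^2e^{-\sigma(x-P)},\tag{3.9}$$
with $C$ independent of $\delta$ and $P$.

In each of the two cases below, a curve $Y$ with $Y'\to\sigma$ is constructed, and $X-Y$ is shown to be bounded above. The following observation is used both times. The running maximum of $X-Y$ is $o(t)$. If it is unbounded, it must therefore increase by less than $1$ on arbitrarily long and late intervals. So there are times $t_l\to+\infty$ such that
$$K_l:=X(t_l)-Y(t_l)+1\to+\infty,\qquad X\le Y+K_l\ \text{ on }[t_1,t_l+l].\tag{3.10}$$

#### 3.5.1 Nonlocal pulling: $\nu<\sqrt r$

Here $2\nu<\sigma$. Fix $\gamma$ with $\nu<\gamma<\min(2\nu,\sigma/2)$, and let $2\kappa=\gamma(\sigma-\gamma)-r>0$.

**The incoming wave.** Let $h$ solve $h_t=h_{xx}+rh$ for $x<bt$, with $h=u_j$ on $x=bt$ and $h=0$ at $t=1$. Writing $\rho=bt-x$,
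$$h(x,t)=\int_0^{t-1}\frac\rho{\sqrt{4\pi\theta^3}}\,e^{r\theta-(\rho-b\theta)^2/4\theta}\,u_j\bigl(b(t-\theta),t-\theta\bigr)\,d\theta.$$
By Lemmas 3.2 and 3.4, $u_j(b\tau,\tau)=e^{-\nu(b-\sigma)\tau+o(\tau)}$. The integrand is therefore, uniformly in $\theta$,
$$e^{-\nu(x-\sigma t)+o(t)}\cdot\frac\rho{\sqrt{4\pi\theta^3}}\,e^{-(\rho-(b-2\nu)\theta)^2/4\theta}.$$
The second factor is a probability density in $\theta\in(0,+\infty)$. Hence $h\le e^{-\nu(x-\sigma t)+o(t)}$ for all $x<bt$.

Suppose that $x/t$ stays in a compact subset of $(2\nu,b)$. Up to an exponentially small fraction, the integral then comes from any given neighbourhood of $\theta/t=(b-x/t)/(b-2\nu)\in(0,1)$. Differentiating the kernel at fixed $t-\theta$ gives, uniformly on this range,
$$h=e^{-\nu(x-\sigma t)+o(t)},\qquad h_x/h\to-\nu,\qquad h_t/h\to\nu\sigma.$$
Define $Y(t)=\sigma t+o(t)$ by $h(Y(t),t)=1$. Then $Y'\to\sigma$, and $h(Y(t)+\xi,t)\to e^{-\nu\xi}$ locally uniformly. Moreover, for large $t$,
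$$h\le e^{-\gamma(x-Y)/2}\quad\text{on }[Y(t),bt].$$
This follows from the bound on $h_x/h$ when $x/t$ is near $\sigma$, and from the exponential bound elsewhere.

**Barrier.** Let $P=Y+K$, and suppose that $X\le P$ on $[t_1,T]$. Set
$$B=h+2\delta e^{-\gamma(x-P)}.$$
For large $t$, one has $B_t-B_{xx}-rB\ge2\kappa\delta e^{-\gamma(x-P)}$. The right-hand side of (3.9), evaluated at $B$, is at most $C(e^{-\gamma K}+\delta^2)e^{-\gamma(x-P)}$. So $B$ is a supersolution if $\delta$ is small and $K$ is then large. It dominates $R$ on $x=P$, and also on $x=bt$ by (3.8). Hence
$$R\le h+2\delta e^{-\gamma(x-P)}\qquad(P\le x\le bt,\ t\le T).\tag{3.11}$$

**Improvement of decay.** Let $\Phi$ be as in Section 2.3, with $c=\sigma$ and $\Phi_i\equiv0$ for $i\in J'$. Let $U$ be a bounded entire solution of (2.2) with $|U_i|\le Ce^{-\beta\xi}$ for $i\in J'$. Then
$$|U-\Phi|\le Ce^{-\gamma\xi}\implies|U-\Phi|\le C'e^{-\sigma\xi/2}.\tag{3.12}$$
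Indeed, let $D$ be the norm of the components of $U-\Phi$ outside $J'$. For large $\xi$,
$$D_t-D_{\xi\xi}-\sigma D_\xi-(r+\kappa)D\le Ce^{-\sigma\xi/2}.$$
Compare $D$ with $C'e^{-\sigma\xi/2}+Ce^{-\kappa(t-t_0)-\gamma\xi}$, and let $t_0\to-\infty$.

**Position.** Suppose that (3.10) holds, and take a limit solution around $(X(t_l),t_l)$. It differs from $e$. The contribution of $h$ vanishes in the limit, since $K_l\to+\infty$. So (3.11), Lemma 3.5 and (3.12) with $\Phi\equiv e$ give $|v|\le Ce^{-\sigma(x-\sigma t)/2}$. This contradicts (G3) and Corollary 2.5.

Hence (3.11) holds for all times with some fixed $K$. Now $u_j-h$ vanishes on $x=bt$, is bounded on $x=P$, and satisfies
$$(\partial_t-\partial_x^2-r)(u_j-h)=O(e^{-\gamma(x-Y)}).$$
The maximum principle gives $|u_j-h|\le Ce^{-\gamma(x-Y)}$. By (3.11) the same bound holds for $|z|$.

The stable manifold theorem, applied in the invariant subspace $\{u_i=0,\ i\in J'\}$, provides a function $\Phi$ with
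$$\Phi-e=e^{-\nu\xi}\mathbf 1_j+O(e^{-\gamma\xi}).$$
By (3.12), all limit solutions along $Y$ satisfy, with a common constant,
$$|U(\xi,t)-\Phi(\xi)|\le Ce^{-\sigma\xi/2}.\tag{3.13}$$

#### 3.5.2 Local pulling: $\nu=\sqrt r=\sigma/2$

Let $Y(t)=\sigma t-\frac3\sigma\ln t$. For any constant $K$ and $y=x-Y(t)-K$,
$$(\partial_t-\partial_x^2-r)\bigl[e^{-\nu y}W(y,t)\bigr]=e^{-\nu y}\mathcal LW,\qquad\mathcal L=\partial_t-\partial_y^2+\frac3{\sigma t}\partial_y-\frac3{2t}.$$

**Two auxiliary functions.** With $\eta=y/\sqrt t$, set
$$W^\pm=(1\mp Mt^{-1/4})\,y\,e^{-\eta^2/4}\pm t^{1/4}(e^{-\eta}-e^{-2\eta}).$$
A direct computation gives, for $y\ge-2$,
$$\pm\mathcal LW^\pm=t^{-3/4}\Bigl[\bigl(\tfrac\eta2-\tfrac94\bigr)e^{-\eta}+\bigl(\tfrac{21}4-\eta\bigr)e^{-2\eta}+\tfrac M4\eta e^{-\eta^2/4}\Bigr]+O(t^{-1}e^{-\eta}).$$
The bracket equals $3$ at $\eta=0$. For large $M$ it exceeds $e^{-\eta}$ on $[0,+\infty)$, and thus also for slightly negative $\eta$. Fix such an $M$. For large $t$ and $y\ge-2$,
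$$\pm\mathcal LW^\pm\ge0,\qquad|W^\pm|\le C|y|,\qquad\mathcal L(e^{-\nu y/4})\le-\tfrac{\nu^2}{16}e^{-\nu y/4}.$$
Moreover, $W^\pm\to y$ locally uniformly as $t\to+\infty$.

**Upper barrier.** Let $L\ge1$, let $P=Y+K$, and suppose that $X\le P$ on $[t_1,T]$. With $y=x-P$, set
$$B=8\delta e^{-\nu y}\Bigl[\frac{W^+(y+L,t)}L-\frac12e^{-\nu y/4}\Bigr].$$
Then $B_t-B_{xx}-rB\ge\frac14\delta\nu^2e^{-5\nu y/4}$. The right-hand side of (3.9), evaluated at $B$, is at most $C\delta^2(1+y)^2e^{-2\nu y}$. So $B$ is a supersolution for small $\delta$, independently of $L$.

For $t$ larger than some $t_L$ and all $y\ge0$, one has
$$W^+(y+L,t)\ge\tfrac34Le^{-y/\sqrt t}.$$
This comes from the first term of $W^+$ when $y+L\le\sqrt t$, and from the second term otherwise. Hence $B\ge2\delta e^{-\nu y-y/\sqrt t}$, and $B\ge R$ on $x=P$.

By Lemma 3.4 and (3.8), $R(bt,t)\le e^{-(\nu(b-\sigma)+\varepsilon)t}$ for some $\varepsilon>0$. So $B\ge R$ on $x=bt$ as well, after increasing $t_L$. If $K$ is larger than some $K(L)$, the region $P\le x\le bt$ is empty before time $t_L$. Therefore
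$$R\le B\le C\delta(1+y/L)e^{-\nu y}\qquad(P\le x\le bt,\ t\le T),\tag{3.14}$$
with $C$ independent of $L$.

**Position.** Suppose that (3.10) holds. A limit solution around $(X(t_l),t_l)$ differs from $e$, and it satisfies (3.14) for every $L$. Together with Lemma 3.5, this gives $|v|\le Ce^{-\sigma(x-\sigma t)/2}$, contradicting (G3) and Corollary 2.5. So $X-Y$ is bounded above. Taking $L=1$ gives
$$|v|\le C(1+x-Y)e^{-\nu(x-Y)}\quad\text{on }[Y(t),bt].\tag{3.15}$$

**Lower barrier.** With $y=x-Y-K'$, let $\underline W=W^-(y-2,t)+e^{-\nu y/4}$. By (3.15),
$$|f_j(u)-r|\,|\underline W|\le Ce^{-\nu K'/2}(1+y)e^{-\nu y/2}.$$
For large $K'$, the function $e^{-\nu y}\underline W$ is thus a subsolution of the equation for $u_j$ on $\{y\ge0,\ x\le bt\}$. At large times it is negative on both boundaries. Since $u_j>0$, a small multiple of it stays below $u_j$.

Let $U$ be a limit solution along $Y$, and let $w=e^{\nu\xi}(U-e)$. For large $\xi$ we have obtained
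$$|w|\le C(1+\xi),\qquad w_j\ge a(\xi-C),\qquad w_t-w_{\xi\xi}+\bigl(\nu^2+D^2V(e)\bigr)w=O(e^{-\nu\xi/2}),$$
with $a>0$. The matrix $\nu^2+D^2V(e)$ is nonnegative, and its kernel is spanned by $\mathbf 1_j$. Lemma 2.3 gives $w=A\xi\mathbf 1_j+O(1)$, where $A\in[a,C]$ does not depend on time. The remainder is uniform, so $A$ is continuous on $\Omega$.

As before, take $\Phi$ in the stable manifold, now with $\Phi-e=\xi e^{-\nu\xi}\mathbf 1_j+O(e^{-\nu\xi})$. Then
$$\bigl|U(\xi+\nu^{-1}\ln A,t)-\Phi(\xi)\bigr|\le Ce^{-\sigma\xi/2}.\tag{3.16}$$

#### 3.5.3 Convergence

In the nonlocal case set $A=1$, so that (3.13) becomes (3.16). Define on $\Omega$
$$\mathcal F[U]=\mathcal E\bigl[U(\cdot+\nu^{-1}\ln A)\bigr].$$
By Proposition 2.4, $\mathcal F$ is continuous, and it decreases strictly along limit solutions unless they are stationary.

By (3.16), the stationary elements of $\Omega$ are fronts of speed $\sigma$ led by $j$. Each such front has exactly one translate with $A=1$. So (G3) shows that $\mathcal F$ has countably many stationary values.

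Both parts of Lemma 2.6 now apply. They give local convergence to a single front, at the position $Y(t)+O(1)$. The convergence is uniform up to $bt$ by Lemma 3.5 and (3.11), or by (3.15). It is uniform from $bt$ to $\ell(t)$ because $b>\bar c$. Proposition 3.1 is proved. ∎

### 3.6 Proof of Theorem 1

Start from the stack of length zero, and apply Proposition 3.1 as long as $\bar c>0$. Each step lowers $V(e_n)$, and there are finitely many critical points. So the process stops, with $\bar c=0$. Then $\sigma=0$, so $J(e_n)$ is empty, and $e_n$ is a local minimum by (G1). The definition of $\bar c$ gives conclusion 1. Conclusion 2 is part of Proposition 3.1.

For conclusion 3, let $e_\pm$ be the last points of the two terraces. After a reflection, assume that $\Delta=V(e_+)-V(e_-)\ge0$. Let $2\varepsilon$ be smaller than all the speeds.

For small $\varepsilon'>0$, inequality (3.3), with $J$ empty, holds on $[\varepsilon't,2\varepsilon t]$ at large times. Comparison with $C(e^{-\alpha(x-\varepsilon't)}+e^{\alpha(x-2\varepsilon t)})$ and interior estimates give
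$$|u-e_+|+|u_x|+|u_t|\le C_{\varepsilon'}e^{-\alpha(x-\varepsilon't)}\qquad(0\le x\le\varepsilon t),\tag{3.17}$$
with $\alpha>0$ independent of $\varepsilon'$. The symmetric bound holds on the left. For small $c>0$, let
$$E_c(t)=\int_{-\varepsilon t}^{\varepsilon t}e^{c(x-ct)}\bigl(\tfrac12u_x^2+V(u)-V(e_+)\bigr)dx.$$
By (3.17) with $\varepsilon'=\varepsilon/4$, uniformly in small $c$,
$$E_c'(t)=-\int_{-\varepsilon t}^{\varepsilon t}e^{c(x-ct)}|u_t+cu_x|^2dx-(\varepsilon+c)\Delta e^{-c(\varepsilon+c)t}+O(e^{-\alpha\varepsilon t/2}).$$
By (3.17) with $\varepsilon'=c/4$, one has $E_c(t)\to0$. Integrating in time,
$$\int_1^{+\infty}\!\!\int_{-\varepsilon t}^{\varepsilon t}e^{c(x-ct)}|u_t+cu_x|^2dx\,dt+\frac\Delta ce^{-c(\varepsilon+c)}\le E_c(1)+C.$$
Let $c\to0$. This forces $\Delta=0$, and Fatou's lemma shows that $u_t$ is square integrable on the cone $|x|\le\varepsilon t$. Since $u_t$ is uniformly continuous, it tends uniformly to zero there. ∎

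### 3.7 Proof of Theorem 2

The proof uses the notion of *transverse* front and Lemma A.1, both given in Appendix A.

**Morse potentials.** A *face* of $Q$ is a set where some species vanish and the others are positive. A smooth function with compact support in a face extends to a perturbation satisfying $(\mathrm H_{\rm Kolm})$: multiply it by a cutoff in the transverse variables.

Apply Sard's theorem to perturbations that are linear on large compact subsets of a face. Generically, all critical points are then nondegenerate within their face. If $e_j=0$, the value $f_j(e)$ can be moved by the perturbation
$$V\mapsto V-\tfrac\tau2u_j^2\chi(u),\tag{3.18}$$
where $\chi\ge0$ is radial about $e$ and supported near $e$. So Morse potentials are dense. They form an open set by compactness.

**Branches of stacks.** Call an admissible stack *regular* if its fronts are transverse and its shorter initial stacks satisfy (G2). By Lemma A.1, a regular stack satisfies (G1) and continues uniquely to nearby potentials. The quantities (1.5) vary continuously along this continuation. By separability, all regular stacks lie on countably many continuous branches, each defined on an open subset of $\mathcal V$.

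By (1.3), the closure of the first $k$ profiles lies in $\{V\ge V(e_k)\}$. Small perturbations with compact support in $\{V<V(e_k)\}$ therefore change neither these fronts nor the quantities (1.5) up to index $k$.

**Property (G2) is generic on each branch.** Each way of failing (G2) defines a locally closed set. It suffices to remove each failure by an arbitrarily small perturbation.

Use (3.18) with $e=e_n$ and $j\in J(e_n)$. By (1.4), all profiles remain solutions. Along $\phi_n$, the coefficient $f_j$ increases by $\tau\chi$, and the other coefficients $f_i$ are unchanged. So only the quantities $r_n$ and $\Lambda_n$ of species $j$ move, and $G_{n-1}(c_n)$ is fixed. If $\Lambda_n>\max(r_{n-1},r_n)$, it is a principal eigenvalue, and it increases strictly with $\tau$.

- *Suppose $\Lambda_n=c_n^2/4$.* If $\Lambda_n=r_{n-1}$, then $c_n=2\sqrt{r_{n-1}}$. Admissibility and (G2) for the shorter stack would then force $\phi_n$ to be led by $j$, contradicting (1.4). So $\Lambda_n$ is an eigenvalue or equals $r_n$. In both cases it increases when $\tau>0$ and $\chi(e_n)=1$.
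- *Suppose $\sigma_i=\sigma_j<c_n$ with $i\ne j$.* For $n\ge1$ and $s<c_n$,
$$G_n(s)=r_n+\Bigl(\sqrt{m_n-r_n}-\frac{c_n-s}2\Bigr)_+^2.$$
This is nondecreasing in $m_n$ and strictly increasing in $r_n$. So $\tau>0$ with $\chi(e_n)=1$ increases $\sigma_j$ and leaves $\sigma_i$ fixed. The same is clear for $n=0$.
- *Suppose $\sigma_j<c_n$ and $p_n=\sqrt{r_n}$.* Then $\sqrt{m_n-r_n}+\sqrt{r_n}=c_n/2$ and $m_n>r_n$. If $m_n=G_{n-1}(c_n)$, take $\tau<0$ and $\chi(e_n)=1$, which moves $r_n$ and not $m_n$. Otherwise $m_n=\Lambda_n$ is an eigenvalue, and a function $\chi$ supported in an annulus moves $m_n$ and not $r_n$. Either way the equality is broken.

**Property (G3) is generic on each branch.** Work on the open subset where (G2) holds and $\sigma<c_n$. Apply Lemma A.1(1) to the following fronts invading $e_n$:

- steep fronts faster than $\sigma$, with free speed;
- steep fronts with prescribed speed $\sigma$ or $c_n$;
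- fronts led by $j$, with prescribed speed $\sigma=\sigma_j$.

Generically they are all transverse, and Lemma A.1(2) then gives (G3).

**Conclusion.** Let $V$ be a Morse potential outside the countably many meagre sets just obtained. Every regular stack of $V$ satisfies (G1), (G2) and (G3), and each admissible extension of it by one front is regular. By induction on the length, every admissible stack is regular. So $(\mathrm H_{\rm gen})$ holds. ∎

## Appendix A. Transversality of the profiles

Let $e$ be internally stable, and let $c\ge2\sqrt{f_i(e)}$ for all $i\in J(e)$. A front invading $e$ lies in a single face, whose linear span is denoted by $E$. In the phase space $E\times E$ of (1.2), consider two sets of solutions converging to $e$.

- The steep solutions form a manifold of dimension $\dim E$.
- Let $j\in J(e)$ with $\mathbf 1_j\in E$. The solutions with $\phi_i=O(e^{-c\xi/2})$ for all $i\in J(e)\setminus\{j\}$ form a manifold of dimension $\dim E+1$.

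Both are obtained by the Lyapunov–Perron method. For a species $i$ required to be steep, let $\omega=\sqrt{c^2-4f_i(e)}$, write $\phi_i=e^{-(c+\omega)\xi/2}\tilde\phi_i$, and use the equation
$$\tilde\phi_i(\xi)=b_i+\int_\xi^{+\infty}k(\zeta-\xi)\bigl(f_i(e)-f_i(\phi(\zeta))\bigr)\tilde\phi_i(\zeta)\,d\zeta,\qquad k(s)=\int_0^se^{-\omega s'}ds'.$$
This formula covers the case $\omega=0$. The other components are treated as in the stable manifold theorem. The manifolds depend smoothly on $(V,c)$ as long as the set of indices with $\omega=0$ does not change. In Section 3.7 this is ensured by (G2).

A steep front, or a front led by $j$, is *transverse* if the corresponding manifold meets the unstable manifold of the wake transversally in $E\times E$. The speed is either *free*, meaning that it counts as an additional unknown, or *prescribed*. In a stack it is free for pushed fronts and prescribed for pulled ones.

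**Lemma A.1 (transversality).**

1. *Let $e$ depend continuously on $V$, in an open set of Morse potentials. Let the speed be free, or prescribed by a continuous function $c(V)$. In the second case, assume that $c(V)$ is unchanged by small perturbations with compact support in $\{V<V(e)\}$. Then generically all fronts of the class considered are transverse.*
2. *There is no transverse steep front with prescribed speed. A transverse steep front with free speed, or a transverse front led by $j$ with prescribed speed, is isolated up to translation. It persists under perturbation, and its wake is internally stable.*

*Proof.* 1. Let $\phi$ be a front with wake $e'$. A nonzero covector annihilating both tangent spaces corresponds to a nonzero $E$-valued solution of the adjoint equation
$$\psi''-c\psi'=D^2V(\phi)\psi.$$
A perturbation $W$ separates the two manifolds in this direction at the rate $\int\psi\cdot\nabla W(\phi)\,d\xi$. Let us find $W$ for which this rate is nonzero.

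The unstable eigenvalues at $e'$ are real, with orthogonal eigendirections in $E$. So $|\phi-e'|$ has positive derivative on some left half-line. By (1.3), $\phi$ stays away from $e'$ afterwards. On a smaller half-line $I$, the profile is therefore an embedded arc which is never visited again and lies in $\{V<V(e)\}$.

If $\psi$ is not parallel to $\phi'$ at some point of $I$, take $W$ supported near that point, vanishing on the arc, with a suitable normal gradient. Otherwise $\psi=a(\xi)\phi'$ on $I$, and the rate equals $-\int a'W(\phi)\,d\xi$. If this vanishes for every $W$, then $a$ is a nonzero constant. The function $\phi'$ then solves both the linearized and the adjoint equation on $I$. This gives $c\phi''=0$ on $I$, which is impossible.

Now describe a front by its speed, a point on a small sphere in the local unstable manifold, a point in the local manifold at $e$, and the flight time between them. Restrict these data to compact sets, require the first point to project into a compact subset of the face, and require the profile to stay in $Q$. Locally in $V$, countably many such compact families exhaust the fronts.

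For each family, the potentials having a nontransverse member form a closed set. Given such a potential, compactness provides finitely many perturbations as above which make the intersection problem a submersion at every member. They do not change $e$, nor a prescribed speed. By Sard's theorem, arbitrarily small combinations of them make all members transverse. So each of these closed sets is nowhere dense.

2. Let $\iota$ be the Morse index of $V|_E$ at $e'$. The unstable manifold has dimension $\dim E-\iota$. A transverse intersection therefore has dimension $-\iota$ for a steep front with prescribed speed, and $1-\iota$ in the two other cases. It contains an orbit, so its dimension is at least $1$.

The first case is thus impossible. In the other two, $\iota=0$ and the orbit is isolated. The basis vectors outside $E$ are eigenvectors of $D^2V(e')$ with eigenvalues $-f_i(e')\ne0$, so $e'$ is internally stable.

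Persistence follows from the implicit function theorem. Near each end, a nonvanishing species either has a positive limit, or is equivalent to a positive multiple of a given exponential. For a locally pulled leading species, this exponential is multiplied by $\xi$. These multiples vary continuously, so the positivity and the type of the front are preserved. ∎

## Appendix B. Coupled Ginzburg–Landau equations

Let $N=d$ and
$$V(u)=-\frac12\sum_ia_iu_i^2+\frac14\sum_{i,k}b_{ik}u_i^2u_k^2,\qquad f_i(u)=a_i-\sum_kb_{ik}u_k^2,$$
where $(b_{ik})$ is symmetric positive definite.

**Proposition B.1.** *Suppose that $V$ is Morse and that (G2) holds for the admissible stacks issued from $e_0$. Then (G1) and (G3) hold for them as well. These stacks are finite in number, and all their fronts are pulled.*

*Proof.* Within its face, the Hessian at a critical point is $(2b_{ik}e_ie_k)$, which is positive definite. This gives (G1).

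For (G3), the argument is that of Brezis and Oswald [BO]. Let $\phi$ and $\psi$ be two fronts led by $j$, with the same speed $c=\sigma$ and in the same face. Translate them so that their leading coefficients agree. By (3.12) and (3.16), $w=e^{c\xi/2}(\phi-\psi)$ is then bounded. With $\rho_i=\phi_i'/\phi_i-\psi_i'/\psi_i$,
$$\Bigl[e^{c\xi}\sum_i(\phi_i^2-\psi_i^2)\rho_i\Bigr]'=e^{c\xi}\Bigl[\sum_i(\phi_i^2+\psi_i^2)\rho_i^2+\sum_{i,k}b_{ik}(\phi_i^2-\psi_i^2)(\phi_k^2-\psi_k^2)\Bigr].$$
The left bracket vanishes at $-\infty$, because logarithmic derivatives are bounded by Harnack's inequality.

It also vanishes at $+\infty$. The species absent from $e$, other than $j$, are $o(e^{-c\xi/2})$. Each remaining term equals
$$(1+\psi_i/\phi_i)\,w_i\bigl(w_i'-(c/2+\psi_i'/\psi_i)w_i\bigr).$$
This tends to zero by Lemma 2.3, using $\psi_j'/\psi_j\to-c/2$ in the locally pulled case. Hence $\phi=\psi$, and each face contains at most one such front.

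If $\phi$ is steep with $c\ge\sigma$, repeat the argument with $\psi\equiv e$. For the indices with $e_i=0$, use instead
$$(w_iw_i')'=w_i'^2+\bigl(c^2/4-f_i(\phi)\bigr)w_i^2\ge\bigl(f_i(e)-f_i(\phi)\bigr)w_i^2.$$
This yields $\phi\equiv e$, so there is no such steep front. ∎

As an example, take $0<b<a<1$ and
$$\partial_tu_1=\partial_x^2u_1+u_1(1-u_1^2-bu_2^2),\qquad\partial_tu_2=\partial_x^2u_2+u_2(a-bu_1^2-u_2^2).$$
This potential is Morse. From $e_0=0$, the first front has speed $2$ and is led by the first species. Its second component vanishes: the function $w=e^\xi\phi_2$ is bounded and satisfies $w''\ge(1-a)w$. So $e_1=(1,0)$, and for the second species
$$r_1=a-b,\qquad\Lambda_1=m_1=a,\qquad p_1=1-\sqrt b.$$
Property (G2) reduces to $\sqrt b+\sqrt{a-b}\ne1$.

Under this condition, every nonnegative compactly supported initial condition containing both species develops two fronts on each side. The second one leaves the coexistence state behind it and travels at the speed
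$$\nu+\frac{a-b}\nu,\qquad\nu=\min\bigl(1-\sqrt b,\sqrt{a-b}\bigr).$$
It is nonlocally pulled exactly when $\sqrt b+\sqrt{a-b}>1$.
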